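\documentclass[10pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand\an{^{\mathrm{an}}}
\newcommand\vol{\mathrm{vol}}
\newcommand\Gal{\mathrm{Gal}}
\newcommand\Tr{\mathrm{Tr}}
\newcommand\bbd{\mathbb{D}}
\newcommand\bbf{\mathbb{F}}
\newcommand\bbp{\mathbb{P}}
\newcommand\bbq{\mathbb{Q}}
\newcommand\cH{\mathcal{H}}
\newcommand\cO{\mathcal{O}}
\newcommand\cP{\mathcal{P}}
\newcommand\cQ{\mathcal{Q}}
\newcommand\cT{\mathcal{T}}
\newcommand\cU{\mathcal{U}}

\title{Semistable bundles and positive metrics on non-Archimedean curves.}
\author{Claude}
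\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Shou-Wu Zhang has conjectured a non-Archimedean Narasimhan--Seshadri theorem: a vector bundle $E$ on a curve should be strongly semistable exactly when the normalised tautological bundle on $\bbp(E)$ carries an integrable semipositive metric. We disprove this over every nontrivially valued complete field of positive characteristic, by an explicit bundle for which not even a bounded plurisubharmonic metric exists. Over every such field of characteristic zero, $p$-adic fields included, we prove that semistability is equivalent to the existence of a continuous integrable metric that is nef in Zhang's sense.
\end{abstract}

\tableofcontents

\section*{Introduction.}

\paragraph{The Narasimhan--Seshadri theorem and Zhang's conjecture.} Let $E$ be a vector bundle of rank $r$ on a smooth projective curve $C$, and let $\pi:\bbp(E)\to C$ be the bundle of its rank one quotients. The \textit{normalised tautological bundle} is the $\bbq$-line bundle
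$$L_E:=\cO_{\bbp(E)}(1)-\tfrac1r\,\pi^*\det E.$$
It is nef if and only if $E$ is strongly semistable, which in characteristic zero simply means semistable \cite{Miy}. Over the complex numbers, the theorem of Narasimhan and Seshadri \cite{NS} provides a smooth semipositive metric on $L_E$ when $E$ is polystable. Semistability is not enough, as Demailly, Peternell and Schneider showed with a non-split extension on an elliptic curve \cite[Example 1.7]{DPS}.

Over a non-Archimedean field, an extension of bundles can be made split on the special fibre by rescaling, and one expects this distinction to disappear. In his work on heights of nef line bundles, Zhang proposes the following.

\bigskip\noindent\textbf{Conjecture} (\cite[Conjecture 2.1.5]{ZhII})\textbf{.} A vector bundle $E$ on a curve over a complete non-Archimedean field is geometrically strongly semistable if and only if $L_E$ admits an integrable semipositive metric.

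\bigskip
Since $L_E$ is not ample, two notions of positivity must be kept apart. Following \cite[\S1.1]{ZhI}, a continuous metric is \textit{semipositive} if it is a uniform limit of nef model metrics. It is \textit{nef} if it becomes semipositive upon adding arbitrarily small multiples of a fixed semipositive metric. Semipositive metrics are nef, nef metrics are integrable, and the two notions agree on ample line bundles. With either notion, a metric forces $L_E$ to be nef, so the content of the conjecture is existence.

\paragraph{Reduction of bundles.} The natural way to produce a metric is to find a good model of $E$. Langton's theorem \cite{Lan} gives models with semistable reduction. In residue characteristic $p$ this does not suffice, because Frobenius destroys semistability \cite{Gie}. Deninger and Werner \cite{DW} attach $p$-adic representations to bundles that acquire strongly semistable reduction on a finite cover, and they ask whether all semistable bundles of degree zero do so. This is related to a question of Faltings \cite{Fal}, on which see \cite{XZ} for recent progress. For quiver representations, the finite-dimensional problem of finding distinguished non-Archimedean norms is studied in \cite{BB}. We know of no earlier existence theorem for $L_E$ in residue characteristic $p$ that covers all semistable bundles, and of no earlier obstruction other than instability.

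Our first result is that the conjecture is false, whichever notion of positivity is used.

\bigskip\noindent\textbf{Theorem A.} Let $K$ be a non-Archimedean field of characteristic $p>0$, and let $r\geq 2$. There is a geometrically strongly semistable bundle $E$ of rank $r$, on a curve of genus $p^2$ over $K$, such that $L_E$ admits no nef metric, and hence no semipositive metric. In fact, over the completed algebraic closure of $K$, there is no bounded metric on $L_E$ whose pull-back to every curve is subharmonic.

\bigskip
Our second result is that, for nef metrics, this failure is confined to fields of positive characteristic. It makes no assumption on the value group, on the residue field, or on the reduction of $C$ and $E$.

\bigskip\noindent\textbf{Theorem B.} Let $K$ be a non-Archimedean field of characteristic zero, and let $E$ be a vector bundle on a curve over $K$. The following are equivalent:
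\begin{enumerate}
\item $E$ is semistable;
\item $L_E$ admits a nef metric, which is in particular continuous and integrable.
\end{enumerate}

\medskip
When $K$ is algebraically closed, the metric comes from a family of ultrametric norms on the fibres of $E^\vee$. See Theorem \ref{thm:cauchy} for the precise construction.

\paragraph{Strategy of proof.} The bundle in Theorem A is fixed by Frobenius up to a twist. Such bundles can move in families, as Laszlo \cite{Las} discovered on a curve of genus two in characteristic two (see also \cite{EL,Yan}). We write down a family in every characteristic using a $2\times2$ matrix. The iterates of this matrix stay bounded near some points of the curve and grow exponentially at others, in imitation of the supersingular and ordinary points on modular curves of $\mathcal D$-elliptic sheaves \cite{LRS}. A bounded positive metric would then violate Harnack's inequality.

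For Theorem B we consider families of lattices in $E$ that are locally spanned by multivalued sections, up to a twist of degree $\epsilon$. Two such families can be added, and their distance is controlled by the volume of their sum. This use of volumes and maxima of norms comes from \cite{BE} and \cite[\S\S1.2, 1.5]{Reb}. It shows that families of almost maximal volume converge uniformly as $\epsilon\to0$, once two things are known.

The first is that the volume can be made almost constant on the whole Berkovich curve. We obtain this from almost purity and a Birkhoff factorisation on discs. The second is an a priori bound. As in \cite{Lan,UY}, an unbounded sequence should produce a destabilising subbundle. We construct it formally using Ax's lemma \cite{Ax}, and algebraise it by counting vanishing orders, as in \cite{Bos}. Ax's lemma is the step with no counterpart in characteristic $p$.

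\paragraph{Thoughts.} Theorem B does not assert that its metric is semipositive in the stricter sense. That would require an exactly nef model of $L_E$, whereas our approximating models have curvature bounded below by $-\epsilon$ times a fixed measure. Over $p$-adic fields, the existence of an exactly nef model is closely tied to the question of Deninger and Werner, and we do not address it. It would also be interesting to know which bundles in characteristic $p$ do admit a nef metric, and whether Theorem B extends to numerically flat bundles on varieties of higher dimension.

\paragraph{Organisation of the paper.} Section \ref{sect:11} collects the facts about metrics used in both parts. The rest of Section \ref{sect:1} proves Theorem A. Section \ref{sect:2} is devoted to Theorem B. Its two main technical results are Propositions \ref{prop:fill} and \ref{prop:estimate}, which are combined in Section \ref{sect:25}.

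\section*{Notation.}

A \textit{non-Archimedean field} $K$ is complete for a nontrivial ultrametric absolute value. Its valuation ring is $K^\circ$ and its residue field is $\tilde K$. Curves are smooth, projective and geometrically connected, and semistability is tested over an algebraic closure. We write $Y\an$ for the Berkovich analytification of $Y$, and $\cH(x)$ for the completed residue field at $x$. A \textit{geometric point} is a point with values in an algebraically closed non-Archimedean extension $\Omega$ of $K$. Metrics on $\bbq$-line bundles are written additively: a metric is identified with its weights $\phi=-\log|e|$ in local frames $e$. A metric is \textit{bounded} if it differs from a model metric by a bounded function.

\section{Frobenius-periodic bundles in positive characteristic.}\label{sect:1}

\subsection{Preliminaries: metrics and potential theory.}\label{sect:11}

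In this subsection $K$ has arbitrary characteristic. Let $N$ be a $\bbq$-line bundle on a projective variety $Y$.

\begin{definition}
A continuous metric $\phi$ on $N$ is \textit{semipositive} if it is a uniform limit of nef model metrics. It is \textit{nef} if there is a semipositive metric $\chi$ on some $\bbq$-line bundle $M$ such that $\phi+\epsilon\chi$ is semipositive for every rational $\epsilon>0$.
\end{definition}

Both properties are preserved by pull-back and by ground field extension. A nef metric is integrable, being the difference of the semipositive metrics $\phi+\chi$ and $\chi$. A \textit{Fubini--Study metric} is one of the form
\begin{equation}\label{eq:fs}
\max_i\, m_i^{-1}\log|s_i|,
\end{equation}
for finitely many sections $s_i$ of $m_iN$ without common zeros. We use two standard facts.

\begin{itemize}
\item[(M1)] Fubini--Study metrics are nef model metrics. If $N$ is ample, every semipositive metric on $N$ is a uniform limit of Fubini--Study metrics \cite[Sections 5 and 7]{BE}.
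\item[(M2)] Let $K$ be algebraically closed. Suppose a metric has the form \eqref{eq:fs} near each point of $Y\an$, with local analytic sections $s_i$ without common zeros. Then it is a nef model metric. Indeed, it is locally piecewise $\bbq$-linear and semipositive, and both properties are local \cite[Section 6]{GK}, \cite[Sections 2--3]{GM}.
\end{itemize}

\begin{lemma}\label{lem:nef}
If $\phi$ is a nef metric on $N$ and $\psi$ is a semipositive metric on an ample $\bbq$-line bundle $B$, then $\phi+\psi$ is semipositive.
\end{lemma}
\begin{proof}
Choose $n$ such that $nB-M$ is ample, and a Fubini--Study metric $\chi'$ on it. For rational $0<\delta<1$, the metric
$$\left(\phi+\tfrac\delta n\chi\right)+\tfrac\delta n\chi'+(1-\delta)\psi$$
on $N+B$ is semipositive. It converges uniformly to $\phi+\psi$ as $\delta\to0$.
\end{proof}

Now let $K$ be algebraically closed and let $C$ be a curve. We use the potential theory of \cite{Thu} (see also \cite{BR}), normalised by $dd^c\log|f|=\delta_{\mathrm{div} f}$, and we write $\rho$ for the path distance on $C\an$. A metric is \textit{subharmonic} if its weights are. Nef metrics on curves are subharmonic, since their weights are local uniform limits of subharmonic functions.

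Given a $\bbq$-line bundle $N$ on $C$ and a point $\zeta$ of type 2, solving the Laplace equation on a skeleton gives a model metric $\theta_{N,\zeta}$ with curvature $(\deg N)\delta_\zeta$. If $\theta$ is a subharmonic metric on $N$, the following Harnack inequality applies to $\theta-\theta_{N,\zeta}$.

\begin{lemma}\label{lem:harnack}
Let $u:C\an\to[-\infty,\infty)$ be $\kappa\delta_\zeta$-subharmonic, so that $dd^cu\geq-\kappa\delta_\zeta$, and assume $u\not\equiv-\infty$. Then $\kappa\geq0$ and $u\leq u(\zeta)$. Moreover, for every point $x$ of type 2 or 3,
$$u(x)\geq u(\zeta)-\kappa\,\rho(\zeta,x).$$
\end{lemma}
\begin{proof}
The measure $\nu=dd^cu+\kappa\delta_\zeta$ is positive of mass $\kappa$. We have $u(x)=u(\zeta)-\int j_\zeta(x,y)\,d\nu(y)$, where the potential kernel grounded at $\zeta$ satisfies $0\leq j_\zeta(x,y)\leq\rho(\zeta,x)$.
\end{proof}

\subsection{A bundle fixed by Frobenius.}\label{sect:12}

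For the rest of Section \ref{sect:1}, $K$ has characteristic $p$ and $q:=p^2$. Set
$$f(z)=z^3+\alpha z+\beta:=\begin{cases}z^3-z&\text{if $p$ is odd,}\\ z^3+1&\text{if $p=2$.}\end{cases}$$
This polynomial has three distinct roots, all in $\bbf_q$, and one of them is $-1$. Let $C$ be the curve over $K$ given by
$$y^{q+1}=f(z)/(z+1)^2.$$
It is defined over $\bbf_p$. The map $z:C\to\bbp^1$ has degree $q+1$. It is totally ramified above the roots of $f$ and above $\infty$, and unramified elsewhere, so $C$ has genus $q$. Let $S$ be the reduced divisor formed by the four ramification points, which are defined over $\bbf_q$. Let $F:C\to C$ be the $K$-linear Frobenius $(z,y)\mapsto(z^q,y^q)$.

Fix $t\in K$ with $|t|>1$, and put
$$h(z):=\frac{f(z)-f(t)}{z-t}=z^2+tz+t^2+\alpha,\qquad \Phi(z):=\begin{pmatrix}1&z-t\\ h(z)/f(t)&-1\end{pmatrix}.$$
Then
\begin{equation}\label{eq:phi}
\Tr\,\Phi=0,\qquad \det\Phi=-f(z)/f(t).
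\end{equation}
The entries have degree at most two, so $\Phi$ is a map $\cO_C^2\to z^*\cO(2)^2$, invertible away from $S$. We define
$$E:=\ker\left(\cO_C^2\xrightarrow{\ \Phi\ }z^*\cO(2)^2|_S\right).$$

\begin{proposition}\label{prop:periodic}
The bundle $E$ has rank $2$ and degree $-4$, and $\Phi$ induces an isomorphism
$$F^*E\simeq E\otimes z^*\cO(2)\otimes\cO_C(-qS).$$
In particular, $E$ is geometrically strongly semistable.
\end{proposition}
\begin{proof}
We may assume that $K$ is algebraically closed. Away from $S$, both $E$ and $F^*E$ equal $\cO_C^2$, and there is nothing to prove.

Let $x\in S$, and let $s$ be a uniformiser at $x$ defined over $\bbf_q$, so that $F^*s=s^q$. Put $\varpi=z-z(x)$. If $z(x)=\infty$, put instead $\varpi=1/z$ and replace $\Phi$ by $z^{-2}\Phi$. In both cases $\varpi$ is a unit times $s^{q+1}$.

The matrix $\Phi(x)$ is nonzero, and it is nilpotent by \eqref{eq:phi}. Choose a basis $e_1,e_2$ of $K^2$ with $\Phi(x)e_2=e_1$ and $\Phi(x)e_1=0$. In this basis,
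$$\Phi=\begin{pmatrix}\varpi a_1&1+\varpi a_2\\ \varpi a_3&\varpi a_4\end{pmatrix}$$
with the $a_i$ regular at $x$. Since $\det\Phi$ vanishes to order exactly one in $\varpi$, the function $a_3$ is a unit.

Near $x$, the bundle $E$ has basis $(e_1,se_2)$. Hence $F^*E\subset\cO_C^2$ has basis $(e_1,s^qe_2)$, while $s^qE$ has basis $(s^qe_1,s^{q+1}e_2)$. The matrix of $\Phi$ between the last two bases is
$$\begin{pmatrix}s^{-q}\varpi a_1&1+\varpi a_2\\ s^{-q-1}\varpi a_3&s^{-1}\varpi a_4\end{pmatrix}.$$
It is regular, and modulo $s$ it is antidiagonal with nonzero entries. This proves the isomorphism, and the local bases show that $\deg E=-4$.

Every $(F^n)^*E$ is therefore a twist of $E$ by a line bundle, so the difference between its maximal and minimal slopes does not depend on $n$. If some $(F^n)^*E$ were unstable, each further pull-back would multiply this difference by at least $q$. Hence all of them are semistable. Finally, $F$ differs from the square of the absolute Frobenius by an automorphism of $K$, so $E$ is strongly semistable.
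\end{proof}

\subsection{Growth of the Frobenius cocycle.}\label{sect:13}

From now on $K$ is algebraically closed, which is harmless for Theorem A. Put $\Psi:=\sqrt{f(t)}\,\Phi$, so that $\det\Psi=-f(z)$ and $\Psi^2=f(z)\,\mathrm{Id}$. Consider the products
$$\Psi_n:=\Psi(z)\Psi(z^q)\cdots\Psi(z^{q^{n-1}})$$
on the affinoid domain $U:=\{|z|\leq1,\ |f(z)|=1\}\subset C\an$. This domain is stable under $F$, and $|\det\Psi_n|=1$ on it. We use maximum norms on vectors and matrices.

\begin{lemma}\label{lem:growth}
There are a point $\zeta\in U$ of type 2, a point $x_1\in U(K)$ and a row vector $\ell\in K^2$ of norm one such that
$$\sup_n\|\Psi_n(\zeta)\|<\infty,\qquad \|\ell\,\Psi_{2n}(x_1)\|=|t|^n.$$
\end{lemma}
\begin{proof}
As $q\geq4$, there is $b\in\bbf_q$ with $f(b)\neq0$. Let $\zeta$ be any point of type 2 with $|z-b|(\zeta)<1$. Since $z^{q^i}-b=(z-b)^{q^i}$, the matrices $\Psi(z^{q^i})$ converge at $\zeta$ to $\Psi(b)$. The square of $\Psi(b)$ is a scalar of absolute value one, so $\Psi(b)$ is an isometry for the norm $\max(\|v\|,\|\Psi(b)v\|)$ on $\cH(\zeta)^2$. For this norm, all but finitely many of the $\Psi(z^{q^i})$ have operator norm at most one. This gives the first assertion.

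For the second, a direct computation gives
\begin{align*}
\Tr\big(\Psi(a)\Psi(a')\big)&=2f(t)+(a-t)h(a')+(a'-t)h(a)\\
&=-(a-a')^2\,t+(a+a')(aa'+\alpha)+2\beta.
\end{align*}
Take $a\in\bbf_{q^2}\setminus\bbf_q$ and $a'=a^q$. Then the trace has absolute value $|t|$, while the determinant $f(a)f(a')$ has absolute value one. So $\Psi(a)\Psi(a^q)$ has an eigenvalue of absolute value $|t|$. Let $\ell$ be a corresponding left eigenvector of norm one, and let $x_1$ be a point with $z(x_1)=a$. We conclude because $\Psi_{2n}(x_1)=(\Psi(a)\Psi(a^q))^n$.
\end{proof}

\subsection{Non-existence of bounded metrics.}\label{sect:14}

\begin{proof}[Proof of Theorem A]
Suppose first that $r=2$, with $E$ as above. By Proposition \ref{prop:periodic} we have a morphism
$$g:\bbp(E)\simeq\bbp(F^*E)\to\bbp(E)$$
covering $F$. Since normalised tautological bundles commute with base change and are insensitive to twists, we also have an isomorphism $g^*L_E\simeq L_E$. Over $U$ the bundle $E$ is trivial, points of $\bbp(E)$ are pairs $(x,[\ell])$ with $\ell$ a nonzero row vector, and
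$$g^n(x,[\ell])=\big(F^n(x),[\ell\,\Psi_n(x)]\big).$$

Let $\phi_0$ be the metric on $L_E$ over $U$ defined by the maximum norm. The fibre of $-2L_E$ at $(x,[\ell])$ is spanned by $\ell^{\otimes2}\otimes\delta$, where $\delta$ is the standard generator of $\det E$. The isomorphism sends this vector to $(\ell\Psi)^{\otimes2}\otimes(\det\Psi)^{-1}\delta$. As $|\det\Psi|=1$ on $U$, it follows that
\begin{equation}\label{eq:cocycle}
\big((g^n)^*\phi_0-\phi_0\big)(x,[\ell])=\log\frac{\|\ell\,\Psi_n(x)\|}{\|\ell\|}.
\end{equation}

Assume that $\phi$ is a bounded metric on $L_E$ whose pull-back to every curve is subharmonic. A nef metric would be an example. Take $\zeta$, $x_1$ and $\ell$ from Lemma \ref{lem:growth}, and let $\sigma:C\to\bbp(E)$ be the section that extends the constant section $[\ell]$ on $C\setminus S$. The metrics
$$\theta_n:=(g^n\circ\sigma)^*\phi$$
are subharmonic, and they all live on the same $\bbq$-line bundle $N:=\sigma^*L_E$.

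Since $\phi-\phi_0$ is bounded over $U$, and $U$ is stable under $F$, formula \eqref{eq:cocycle} gives
$$\theta_n-\theta_{N,\zeta}=\log\|\ell\,\Psi_n\|+O(1)\quad\text{on }U,$$
uniformly in $n$. By Lemma \ref{lem:harnack}, the left-hand side is maximal at $\zeta$. Therefore
$$n\log|t|=\log\|\ell\,\Psi_{2n}(x_1)\|\leq\log\|\ell\,\Psi_{2n}(\zeta)\|+O(1)\leq O(1),$$
which is absurd.

For $r>2$, let $x_\infty$ be the point above $z=\infty$, which is defined over $\bbf_p$. The bundle $E':=E\oplus\cO_C(-2x_\infty)^{r-2}$ is geometrically strongly semistable of slope $-2$. The restriction of $L_{E'}$ to $\bbp(E)\subset\bbp(E')$ differs from $L_E$ by the pull-back of a $\bbq$-line bundle of degree zero on $C$. The latter has a model metric with zero curvature. A metric on $L_{E'}$ as in the theorem would thus give one on $L_E$.
\end{proof}

\section{Lattices and nef metrics in characteristic zero.}\label{sect:2}

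Until Section \ref{sect:26}, $K$ is algebraically closed of characteristic zero. The bundle $E$ on $C$ has rank $r$, degree $d$ and slope $\mu=d/r$.

\subsection{Lattices and volumes.}\label{sect:21}

Let $V$ be an $r$-dimensional vector space over a non-Archimedean field $\Omega$. A \textit{lattice} in $V$ is the $\Omega^\circ$-module $\langle\Sigma\rangle$ generated by a finite spanning set $\Sigma$. By Cramer's rule, any $r$ elements of $\Sigma$ with largest exterior product form a basis of it. For $c\in|\Omega^\times|$ we write $c\Lambda$ for $a\Lambda$, where $|a|=c$.

Two lattices $\Lambda,\Lambda'$ admit bases of the form $(e_i)$ and $(a_ie_i)$. The numbers $\lambda_i=\log|a_i|$, in decreasing order, form the \textit{relative spectrum} of $\Lambda'$ with respect to $\Lambda$. The Goldman--Iwahori distance \cite{GI} is $d_\infty(\Lambda,\Lambda')=\max_i|\lambda_i|$. A lattice defines a norm on $V^\vee$ by
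$$\|\ell\|_\Lambda:=\max_{v\in\Lambda}|\ell(v)|,$$
and we have $\big|\log\|\ell\|_\Lambda-\log\|\ell\|_{\Lambda'}\big|\leq d_\infty(\Lambda,\Lambda')$.

Given a norm on $\det V$, we put
$$\vol(\Lambda):=\max_{v_i\in\Lambda}\log|v_1\wedge\dots\wedge v_r|.$$
The maximum may be taken over any generating set. Computing in the bases above, we find
\begin{equation}\label{eq:d1}
d_\infty(\Lambda,\Lambda')\leq\sum_i|\lambda_i|=2\,\vol(\Lambda+\Lambda')-\vol(\Lambda)-\vol(\Lambda').
\end{equation}
This is the expression of the $d_1$-distance through volumes of maxima of norms, as in \cite[\S1.2]{Reb}.

\subsection{Positive lattice fields.}\label{sect:22}

We first fix a polarisation. Choose $y_0\in C(K)$ and a nonconstant rational function $h$ whose only pole is $y_0$, of order $n_0$. Near $y_0$ we can write $h=z^{-n_0}$ for an analytic coordinate $z$. After multiplying $h$ by a small constant, $\{|h|\geq1\}$ is the closed disc $\bbd=\{|z|\leq1\}$. Let $\zeta$ be its Shilov point.

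We endow $A:=\cO_C(y_0)$ with the Fubini--Study metric $\psi$ for which the canonical section has norm $\max(1,|h|)^{-1/n_0}$. Its curvature is $\delta_\zeta$, and $A$ has a frame of constant norm one on $\bbd$. We endow $\det E$ with the metric $\theta:=\theta_{\det E,\zeta}$, and use it to measure volumes.

For $x\in C\an$, let $\bar x$ denote the associated geometric point with values in the completed algebraic closure of $\cH(x)$. The absolute Galois group of $\cH(x)$ acts on fibres at $\bar x$.

Let $V$ be a vector bundle on a strictly affinoid domain $U\subset C\an$. A \textit{multisection} $s$ of $V$ is a section of its pull-back under a finite flat surjection $U'\to U$. Its values above a geometric point $x$ form a finite set $s(x)\subset V_x$. Unions, tensor products, exterior products and images of multisections are again multisections, as one sees by taking disjoint unions and fibre products of covers.

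The characteristic polynomial of $s$ has coefficients $c_i\in H^0(U,\mathrm{Sym}^iV)$. By the theory of Newton polygons,
\begin{equation}\label{eq:newton}
\max_{v\in s(x)}|\ell(v)|=\max_{i\geq1}|c_i(\ell)|^{1/i}\qquad(\ell\in V_x^\vee).
\end{equation}
In particular, if $V$ is trivial of rank one, then $\log\max|s|$ is a continuous function $U\to[-\infty,\infty)$. On the interior of $U$ it is locally subharmonic or identically $-\infty$.

\begin{definition}\label{def:positive}
Let $V$ be a vector bundle on $C$ and let $t\in\bbq$. A \textit{$t$-positive lattice field} $\Lambda$ in $V$ assigns a lattice $\Lambda_x\subset V_x$ to each geometric point $x$, subject to the following condition. Every point of $C\an$ has an affinoid neighbourhood, carrying a frame $e$ of $A$ and a multisection $s$ of $V$, on which
$$\Lambda_x=|e(x)|^t\,\langle s(x)\rangle.$$
For rational $\epsilon>0$, we denote by $\cP_\epsilon(E)$ the set of $(\epsilon-\mu)$-positive lattice fields in $E$.
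\end{definition}

The frame may be chosen freely, since a root of a unit is a multisection. A lattice field $\Lambda$ in $E$ gives a norm on $E^\vee$, hence on $\cO_{\bbp(E)}(-1)\subset\pi^*E^\vee$. We write $\phi_\Lambda$ for the dual metric on $\cO_{\bbp(E)}(1)$.

\begin{lemma}\label{lem:formal}
Let $\Lambda$ be a $t$-positive lattice field in $V$.
\begin{enumerate}
\item $\Lambda$ is $t'$-positive for every rational $t'\geq t$. Sums and nonzero scalar multiples of $t$-positive lattice fields are $t$-positive. The fields $\Lambda^{\otimes k}$ and $\wedge^k\Lambda$ are $kt$-positive.
\item For each $x\in C\an$, the lattice $\Lambda_{\bar x}$ is Galois-stable.
\item For any local multisection $s'$, the least $c\geq0$ with $s'(x)\subset c\Lambda_x$ is a continuous function of $x$.
\item For $0\neq\ell\in H^0(C,V^\vee\otimes A^n)$, the function $u(x)=\log\max_{v\in\Lambda_x}|\ell(v)|$ satisfies $dd^cu\geq-(n+t)\delta_\zeta$.
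\item If $\Lambda\in\cP_\epsilon(E)$, then $\vol(\Lambda)$ is a continuous function on $C\an$ satisfying $dd^c\vol(\Lambda)\geq-r\epsilon\,\delta_\zeta$. Moreover, $\phi_\Lambda+(\epsilon-\mu)\pi^*\psi$ is a nef model metric.
\end{enumerate}
\end{lemma}
\begin{proof}
Locally $|e|^{-1}=\max(|h_0|,|h_1|)^{1/n_0}$ for two analytic functions $h_0,h_1$. Multiplying $s$ by suitable roots of their powers proves the first claim in (1). The rest of (1), and (2), follow from the definition.

For (3), Cramer's rule expresses this function as
$$\frac{\max|v\wedge v_2\wedge\dots\wedge v_R|}{|e|^t\max|v_1\wedge v_2\wedge\dots\wedge v_R|},\qquad v\in s'(x),\ v_i\in s(x),$$
where $R$ is the rank of $V$. It is continuous by \eqref{eq:newton}.

In (4), we have locally $u=\log\max|\ell(s)/e^n|-(n+t)\psi$, and the first term is subharmonic. Likewise, in (5), we have locally
$$\vol(\Lambda)=\log\max|s\wedge\dots\wedge s|-r(\epsilon-\mu)\psi-\theta.$$
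The last two terms have total Laplacian $-(r\epsilon-d+d)\delta_\zeta=-r\epsilon\,\delta_\zeta$. Finally, by \eqref{eq:newton}, the metric $\phi_\Lambda+(\epsilon-\mu)\pi^*\psi$ is locally $\max_i i^{-1}\log|c_i|$, so (M2) applies.
\end{proof}

Positive lattice fields are produced from complete intersection curves, in the spirit of \cite{CF}.

\begin{lemma}\label{lem:nonempty}
If $E$ is semistable, then $\cP_\epsilon(E)\neq\emptyset$ for every rational $\epsilon>0$.
\end{lemma}
\begin{proof}
Let $Y=\bbp(E^\vee)$ be the bundle of lines in $E$, and let $\cT$ be the tautological line subbundle of the pull-back of $E$. Put $H=-\cT+\mu A$ and $t=\epsilon-\mu$. Then $H^r=0$ and $H^{r-1}\cdot A=1$. By \cite[Theorem 3.1]{Miy}, $H+\delta A$ is ample for every rational $\delta>0$. We choose $\delta$ with $(r-1)\delta<\epsilon$.

Let $y\in Y(K)$. For $n$ large and divisible, Bertini's theorem gives a smooth connected curve $Z\ni y$ cut out by $r-1$ divisors in $|n(H+\delta A)|$. It is finite and flat over $C$, and
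$$(\cT+tA)\cdot Z=(\epsilon A-H)\cdot Z=n^{r-1}\big(\epsilon-(r-1)\delta\big)>0.$$
For $k$ large and divisible, there is thus a section $\sigma$ of $k(\cT+tA)|_Z$ that does not vanish at $y$.

Given a local frame $e$ of $A$, the solutions $v\in\cT|_Z$ of $v^{\otimes k}=\sigma/e^{kt}$ form a multisection $s$ of $E$. The module $|e|^t\langle s\rangle$ does not depend on $e$, and it contains a nonzero vector of the line $y$.

Using $r$ independent lines in a given fibre, we obtain multisections that span $E$ at that point, hence on a Zariski neighbourhood of it. Finitely many of them span $E$ everywhere, and together they define an element of $\cP_\epsilon(E)$.
\end{proof}

\subsection{Factorisation on discs.}\label{sect:23}

By Lemma \ref{lem:harnack}, the volume of an element of $\cP_\epsilon(E)$ is almost constant on any fixed skeleton when $\epsilon$ is small. It may still drop a long way inside the discs attached to the skeleton. We now repair this.

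In the next two lemmas, $w$ is the coordinate on a closed unit disc with Shilov point $\xi$, and $\cH=\cH(\xi)$ is the completion of $K(w)$ for the Gauss norm. The first lemma is a form of Birkhoff factorisation. We include a proof because the valuation is not discrete.

\begin{lemma}\label{lem:birkhoff}
Every lattice $\Lambda\subset\cH^r$ has a basis $v_1,\dots,v_r\in K[w]^r$ whose determinant has no zero on the closed unit disc.
\end{lemma}
\begin{proof}
The reduction $\tilde\Lambda=\Lambda\otimes_{\cH^\circ}\tilde\cH$ has dimension $r$ over $\tilde\cH=\tilde K(w)$. Let $P\subset\tilde\Lambda$ be the image of $\Lambda\cap K[w]^r$, and let $P_n\subset P$ be the image of the vectors of degree at most $n$. Then $P$ is a $\tilde K[w]$-module. It has rank $r$, because $K(w)$ is dense in $\cH$ and denominators can be taken of Gauss norm one. Moreover,
$$wP_n\subset P_{n+1},\qquad\dim_{\tilde K}P_n\leq r(n+1),$$
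since lifts of $\tilde K$-independent vectors are $K$-independent.

Choose $r$ elements of some $P_{n_1}$ that are independent over $\tilde K[w]$, and let $P'$ be the module they generate. Suppose $P/P'$ contains $l$ classes that are independent over $\tilde K$. For $n$ large we get $l+r(n-n_1+1)\leq\dim P_n\leq r(n+1)$, so $l\leq rn_1$. Hence $P$ is finitely generated, and therefore free of rank $r$.

Lift a basis of $P$ to $v_1,\dots,v_r\in\Lambda\cap K[w]^r$. These vectors form a basis of $\Lambda$ by Nakayama's lemma. Suppose their determinant vanishes at some $b\in K^\circ$. Then $\sum a_iv_i(b)=0$ for some $a_i\in K$ with $\max|a_i|=1$. The vector $(w-b)^{-1}\sum a_iv_i$ lies in $\Lambda\cap K[w]^r$, but its reduction is not in $\bigoplus\tilde K[w]\tilde v_i=P$. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:disc}
Let $\Omega$ be the completed algebraic closure of $\cH$, let $\Lambda\subset\Omega^r$ be a Galois-stable lattice, and let $c\in K$ satisfy $0<|c|<1$. There is a multisection $s$ of $\cO^r$ on the closed unit disc, spanning every fibre, such that
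$$s(\bar\xi)\subset c\Lambda\qquad\text{and}\qquad\vol\langle s(x)\rangle\geq\vol(\Lambda)+2r\log|c|\quad\text{for all }x.$$
\end{lemma}
\begin{proof}
Let $p$ be the characteristic of $\tilde K$ if it is positive, and let $p=1$ otherwise. Choose compatible roots of $w$ and put $\cH_n=\cH(w^{1/p^n})$. This is the completed residue field at the Shilov point of the disc $\bbd_n$ with coordinate $w^{1/p^n}$. Let $\cH_\infty\subset\Omega$ be the completion of $\bigcup_n\cH_n$.

By density, $\Lambda$ has a basis with coordinates in a finite Galois extension $\cH'$ of $\cH_\infty$. We claim that there are finitely many $x_i,y_i\in\cH'^\circ$ with
$$\sum_i x_i\,\sigma(y_i)=\begin{cases}c&\text{if }\sigma=1,\\0&\text{if }\sigma\in\Gal(\cH'/\cH_\infty)\setminus\{1\}.\end{cases}$$
If $p>1$, the field $\cH_\infty$ is perfectoid. Hence $\cH'^\circ$ is almost finite \'etale over $\cH_\infty^\circ$, by \cite[\S6.6]{GR} or \cite[Section 5]{Sch}. In particular, $c$ times the diagonal idempotent of $\cH'\otimes_{\cH_\infty}\cH'$ comes from $\cH'^\circ\otimes\cH'^\circ$, which is the claim. If $p=1$, the extension is unramified because the value group is divisible, and the idempotent itself is integral.

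For $v\in\Lambda\cap\cH'^r$, we obtain
$$cv=\sum_i x_i\,\Tr(y_iv),$$
and $\Tr(y_iv)\in\Lambda\cap\cH_\infty^r$ because $\Lambda$ is Galois-stable. So there is a lattice $\Lambda'$ with a basis in $\cH_\infty^r$ and with $c\Lambda\subset\Lambda'\subset\Lambda$. By density, we may take this basis in $\cH_n^r$ for some $n$. By Lemma \ref{lem:birkhoff}, we may further take it to consist of sections $v_1,\dots,v_r$ on $\bbd_n$ whose determinant does not vanish. This determinant has constant absolute value on $\bbd_n$.

Let $s$ be the multisection formed by $cv_1,\dots,cv_r$. Its values at $\bar\xi$ are Galois conjugates of elements of $c\Lambda$, so they lie in $c\Lambda$. At every point, the volume of $\langle s(x)\rangle$ is at least $\vol(c\Lambda')\geq\vol(c^2\Lambda)$.
\end{proof}

Fix the skeleton $\Gamma$ of a semistable model of $C$, chosen to contain $\zeta$, and put $\rho_\Gamma:=\max_{x\in\Gamma}\rho(\zeta,x)$.

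\begin{proposition}\label{prop:fill}
Let $\Lambda\in\cP_\epsilon(E)$ and $\eta>0$. There is $\Lambda'\in\cP_\epsilon(E)$ that agrees with $\Lambda$ over $\Gamma$ and satisfies
$$\vol(\Lambda')\geq\vol(\Lambda)(\zeta)-r\epsilon\rho_\Gamma-\eta\quad\text{on all of }C\an.$$
\end{proposition}
\begin{proof}
Denote the right-hand side by $m$. By Lemmas \ref{lem:harnack} and \ref{lem:formal}(5), the compact set $Z=\{\vol(\Lambda)\leq m\}$ is disjoint from $\Gamma$. The components of $C\an\setminus\Gamma$ are open discs. Only finitely many of them meet $Z$, and we treat each of these separately.

Let $D$ be such a component. As $Z\cap D$ is compact, it lies in a closed disc $\bbd'\subset D$ whose Shilov point $\xi$ is of type 2 and is not in $Z$. Trivialise $E$ and $A$ on a slightly larger disc. The metrics $\psi$ and $\theta$ have no curvature on $D$, so these frames of $A$ and $\det E$ have constant norm on $\bbd'$. We scale them to have norm one.

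Apply Lemma \ref{lem:disc} to $\Lambda_{\bar\xi}$, with $|c|$ so close to $1$ that $\vol(\Lambda)(\xi)+2r\log|c|>m$. Put
$$\Lambda'_x:=\Lambda_x+\langle s(x)\rangle\ \text{ for $x$ over $\bbd'$},\qquad\Lambda'_x:=\Lambda_x\ \text{ elsewhere}.$$
Since $s(\bar\xi)\subset c\Lambda_{\bar\xi}$, Lemma \ref{lem:formal}(3) shows that $\Lambda'=\Lambda$ near $\xi$. The set $\bbd'\setminus\{\xi\}$ is open in $C\an$, so $\Lambda'$ satisfies Definition \ref{def:positive} at every point. Its volume exceeds $m$ on $\bbd'$ by construction, and on $D\setminus\bbd'$ because this set avoids $Z$.
\end{proof}

\subsection{The a priori estimate.}\label{sect:24}

Fix a frame of $E$ on $\bbd$, and let $\Lambda^0\subset E_{\bar\zeta}$ be the lattice it generates. We use the following result of Ax \cite{Ax}. In residue characteristic zero, it follows by averaging over conjugates.

\begin{lemma}[Ax]\label{lem:ax}
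Let $\cH$ be a non-Archimedean field of characteristic zero. There is a constant $c_0\geq1$ such that, for every $\gamma\in\bar\cH$, some $a\in\cH$ satisfies
$$|a-\gamma|\leq c_0\max_{\sigma\in\Gal(\bar\cH/\cH)}|\sigma\gamma-\gamma|.$$
\end{lemma}

\begin{proposition}\label{prop:estimate}
Assume that $E$ is stable. There are $\epsilon_0>0$ and $c_1>0$ with the following property. For all $\epsilon\leq\epsilon_0$ and $\Lambda\in\cP_\epsilon(E)$, the relative spectrum of $\Lambda_{\bar\zeta}$ with respect to $\Lambda^0$ satisfies $\lambda_1-\lambda_r\leq c_1$.
\end{proposition}
\begin{proof}
Suppose not. Then there are $\epsilon_j\to0$, lattice fields $\Lambda_j\in\cP_{\epsilon_j}(E)$ and an integer $0<m<r$ such that
$$\eta_j:=\exp(\lambda_{m+1,j}-\lambda_{m,j})\to0.$$
We will construct a destabilising subbundle of rank $m$ over an extension of $K$.

\paragraph{1. An approximate line over a disc.} Put $V=\wedge^mE$ and $M_j=\wedge^m\Lambda_j$, so that $M_j$ is $m(\epsilon_j-\mu)$-positive. On $\bbd$, the frame of $E$ gives coordinates $(w^1,\dots,w^R)$ on $V$, and we use the maximum norm in these coordinates. After scaling $\Lambda_j$ by an element of $K^\times$, we may assume that $\lambda_{1,j}+\dots+\lambda_{m,j}=0$. Then
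$$\max_{w\in M_{j,\bar\zeta}}\|w\|=1,\qquad\|w\wedge w'\|\leq\eta_j\quad\text{for }w,w'\in M_{j,\bar\zeta},$$
where the exterior product is taken in $\wedge^2V$.

Choose a basis of $\Lambda_{j,\bar\zeta}$ that is algebraic over $\cH(\zeta)$. One of the exterior products of $m$ basis vectors has norm one. We divide it by a coordinate of absolute value one. After passing to a subsequence and renumbering the coordinates, this gives a decomposable algebraic vector $w_j\in M_{j,\bar\zeta}$ with $\|w_j\|=1$ and $w_j^1=1$. We then have
$$\|w-w^1w_j\|\leq\eta_j\quad\text{for all }w\in M_{j,\bar\zeta}.$$

By Lemma \ref{lem:formal}(2), this applies to the Galois conjugates of $w_j$, which therefore lie within $\eta_j$ of $w_j$. By Lemma \ref{lem:ax} and the density of $K(z)$ in $\cH(\zeta)$, there is $a_j\in K(z)^R$ with $a_j^1=1$ and
\begin{equation}\label{eq:close}
\|a_j(\zeta)-w_j\|\leq c_0\eta_j.
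\end{equation}
We may assume $c_0\eta_j<1$, so that $\|a_j(\zeta)\|=1$.

Choose $b_j\in K^\circ$ such that $a_j$ has no pole on the open disc $D_j=\{|z-b_j|<1\}$. The only boundary point of $D_j$ is $\zeta$. The functions $\log\max\|w\|$ and $\log\max\|w-w^1a_j\|$, with the maxima taken over $w\in M_{j,x}$, are subharmonic on $D_j$ and continuous up to $\zeta$, by \eqref{eq:newton}. The maximum principle gives
\begin{equation}\label{eq:thin}
\|w\|\leq1,\quad\|w-w^1a_j(x)\|\leq c_0\eta_j\qquad\text{for $x$ over $D_j\cup\{\zeta\}$ and $w\in M_{j,x}$}.
\end{equation}
Similarly, the Taylor coefficients of $a_j$ at $b_j$ have norm at most one.

\paragraph{2. The formal limit.} Fix a non-principal ultrafilter $\cU$ on the indices $j$. Let $K'$ be the ring of bounded sequences in $K$, modulo those tending to $0$ along $\cU$. It is a non-Archimedean field containing $K$. For a finite-dimensional $K$-vector space $W$, the space $W\otimes_KK'$ is obtained from $W$ in the same way.

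The sequence $(b_j)$ defines $b\in K'^\circ$, and hence a point $y\in\bbd(K')\subset C(K')$ with formal parameter $T=z-b$. Taking the Taylor expansions of the $a_j$ at $b_j$ coefficient by coefficient, we obtain
$$a\in K'[[T]]^R,\qquad a^1=1,$$
which is a formal section of $V_{K'}$ at $y$. By \eqref{eq:close}, each Pl\"ucker quadric evaluated at $a_j$ has norm at most $c_0\eta_j$ at $\zeta$. The same bound then holds for its Taylor coefficients at $b_j$. So $a$ satisfies the Pl\"ucker relations.

\paragraph{3. A zero estimate.} Let $k\geq1$ and $n$ be integers with $\kappa:=n-km\mu\geq0$. Using the frame of norm one of $A$ on $\bbd$, consider the map
$$H^0\big(C_{K'},(V^\vee)^{\otimes k}\otimes A^n\big)\to K'[[T]],\qquad\ell\mapsto\ell(a^{\otimes k}).$$
We claim that
\begin{equation}\label{eq:zero}
\text{the image of this map has dimension at most }\kappa+1.
\end{equation}
It suffices to show that if $\ell(a^{\otimes k})$ vanishes to order at least $\nu$, for an integer $\nu>\kappa$, then it is zero.

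We may assume $\ell\neq0$, and represent it by a bounded sequence of nonzero sections $\ell_j$ on $C$. Put
$$\gamma_j:=\ell_j(a_j^{\otimes k}),\qquad u_j(x):=\log\max_{v\in M_{j,x}^{\otimes k}}|\ell_j(v)|.$$
The functions $\gamma_j$ are analytic and uniformly bounded on $D_j$. The supremum of the absolute values of the Taylor coefficients of $\gamma_j$ at $b_j$ is $|\gamma_j(\zeta)|$, and these coefficients represent those of $\ell(a^{\otimes k})$. By \eqref{eq:thin} and \eqref{eq:close}, there is a constant $c$, independent of $j$, such that
\begin{equation}\label{eq:compare}
e^{u_j}\leq\max(|\gamma_j|,c\eta_j)\ \text{ on }D_j,\qquad|\gamma_j(\zeta)|\leq\max(e^{u_j(\zeta)},c\eta_j).
\end{equation}

Fix $\tau>0$, and let $x_j$ be the Shilov point of the disc $\{|z-b_j|\leq e^{-\tau}\}$. The first $\nu$ Taylor coefficients of $\gamma_j$ tend to $0$ along $\cU$, and the others are bounded. So the first inequality in \eqref{eq:compare} gives
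$$\lim_\cU u_j(x_j)\leq c'-\nu\tau,$$
with $c'$ independent of $\tau$. On the other hand, $dd^cu_j\geq-(\kappa+km\epsilon_j)\delta_\zeta$ by Lemma \ref{lem:formal}(4). Lemma \ref{lem:harnack} then gives
$$\lim_\cU u_j(\zeta)\leq\lim_\cU\big(u_j(x_j)+(\kappa+km\epsilon_j)\tau\big)\leq c'-(\nu-\kappa)\tau.$$
Letting $\tau\to\infty$, we find $\lim_\cU u_j(\zeta)=-\infty$. By the second inequality in \eqref{eq:compare}, $\lim_\cU|\gamma_j(\zeta)|=0$. Hence $\ell(a^{\otimes k})=0$, which proves \eqref{eq:zero}.

\paragraph{4. Algebraisation; conclusion.} Let $N\subset V_{K'}$ be the smallest subbundle whose completion at $y$ contains $a$. By minimality, no nonzero rational section of $N^\vee$ annihilates $a$. For $n$ large, every section of $N^\vee\otimes A^n$ lifts to $V^\vee\otimes A^n$. So \eqref{eq:zero}, with $k=1$, gives
$$h^0(N^\vee\otimes A^n)\leq n-m\mu+1.$$
By Riemann--Roch, $N$ has rank one.

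Now fix any $k\geq1$, and let $g_C$ be the genus of $C$. For $n$ large, every section of $N^{-k}\otimes A^n$ lifts to $(V^\vee)^{\otimes k}\otimes A^n$. The same argument gives
$$-k\deg N+n+1-g_C\leq h^0(N^{-k}\otimes A^n)\leq n-km\mu+1.$$
Thus $k(m\mu-\deg N)\leq g_C$ for all $k$, and so $\deg N\geq m\mu$.

As $a$ satisfies the Pl\"ucker relations, $N=\det W$ for a subbundle $W\subset E_{K'}$ of rank $m$, and $W$ has slope at least $\mu$. Since $K$ is algebraically closed, $E_{K'}$ is stable. This is a contradiction.
\end{proof}

\subsection{Uniform convergence.}\label{sect:25}

\begin{theorem}\label{thm:cauchy}
Let $E$ be semistable. There are rational numbers $\epsilon_j\searrow0$ and lattice fields $\Lambda_j\in\cP_{\epsilon_j}(E)$ such that
$$\lim_{j,k\to\infty}\ \sup_x\ d_\infty(\Lambda_{j,x},\Lambda_{k,x})=0.$$
\end{theorem}
\begin{proof}
Assume first that $E$ is stable. Put
$$\cQ_\epsilon:=\{\Lambda\in\cP_\epsilon(E):\Lambda_{\bar\zeta}\subset\Lambda^0\},\qquad\beta(\epsilon):=\sup_{\Lambda\in\cQ_\epsilon}\vol(\Lambda)(\zeta).$$
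The set $\cQ_\epsilon$ is stable under sums and increases with $\epsilon$, and $\beta(\epsilon)\leq\vol(\Lambda^0)$. By Lemma \ref{lem:nonempty}, $\cP_\epsilon(E)$ has an element, which we can scale so that $\lambda_1=0$. It then lies in $\cQ_\epsilon$. For $\epsilon\leq\epsilon_0$, Proposition \ref{prop:estimate} gives $\beta(\epsilon)\geq\vol(\Lambda^0)-rc_1$. Hence $\beta(\epsilon)$ decreases to a finite limit $\beta_0$ as $\epsilon\searrow0$.

Choose $\epsilon_j\searrow0$ and $\Lambda_j\in\cQ_{\epsilon_j}$ with $\vol(\Lambda_j)(\zeta)\to\beta_0$. Proposition \ref{prop:fill} does not change the lattice at $\bar\zeta$, so we may further assume that
$$m_j:=\inf_{C\an}\vol(\Lambda_j)\to\beta_0.$$
For $k\geq j$, the sum $\Lambda_j+\Lambda_k$ lies in $\cQ_{\epsilon_j}$. By Lemmas \ref{lem:harnack} and \ref{lem:formal}(5), its volume is maximal at $\zeta$, and is therefore at most $\beta(\epsilon_j)$ everywhere. Now \eqref{eq:d1} gives, at every geometric point,
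$$d_\infty(\Lambda_{j,x},\Lambda_{k,x})\leq2\beta(\epsilon_j)-m_j-m_k.$$
The right-hand side tends to zero, which settles the stable case.

In general, we argue by induction on the rank. If $E$ is not stable, there is an exact sequence $0\to E'\to E\to E''\to0$ of nonzero semistable bundles of slope $\mu$. Let $\Lambda'_j$ and $\Lambda''_j$ be sequences as in the theorem for $E'$ and $E''$. By Lemma \ref{lem:formal}(1), we may use the same $\epsilon_j$ for both.

Cover $C\an$ by the interiors of finitely many affinoid domains $U_\alpha$ that carry splittings $\sigma_\alpha:E''\to E$. The differences $\sigma_\alpha-\sigma_{\alpha'}$ map $E''$ to $E'$. By compactness, Lemma \ref{lem:formal}(3) and the uniform Cauchy property, there is a single $c\in K^\times$ such that
$$(\sigma_\alpha-\sigma_{\alpha'})\Lambda''_j\subset c\Lambda'_j\quad\text{over }U_\alpha\cap U_{\alpha'},$$
for all $\alpha$, $\alpha'$ and all large $j$. The lattices $c\Lambda'_j+\sigma_\alpha\Lambda''_j$ therefore glue to an element $\Lambda_j\in\cP_{\epsilon_j}(E)$. The distance between $\Lambda_j$ and $\Lambda_k$ is the larger of the corresponding distances in $E'$ and $E''$, so this sequence is uniformly Cauchy.
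\end{proof}

\subsection{Passage to the limit and descent.}\label{sect:26}

\begin{proof}[Proof of Theorem B]
Suppose that $L_E$ has a nef metric. Then, for some $M$, the bundles $L_E+\epsilon M$ have nef models, and so are nef, for all rational $\epsilon>0$. Hence $L_E$ is nef, and $E$ is semistable by \cite[Theorem 3.1]{Miy}.

Conversely, let $E$ be semistable, and assume first that $K$ is algebraically closed. Take the lattice fields $\Lambda_j$ of Theorem \ref{thm:cauchy}. The norms they define on $E^\vee$ converge uniformly to a family of ultrametric norms. Accordingly, the metrics $\phi_{\Lambda_j}$ converge uniformly to a continuous metric $\phi_\infty$ on $\cO_{\bbp(E)}(1)$. Put
$$\phi:=\phi_\infty-\tfrac1r\pi^*\theta,$$
which is a metric on $L_E$. For rational $\epsilon>0$, we have
$$\phi+\epsilon\pi^*\psi=\lim_{j\to\infty}\Big(\big(\phi_{\Lambda_j}+(\epsilon-\mu)\pi^*\psi\big)+\pi^*\big(\mu\psi-\tfrac1r\theta\big)\Big)$$
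uniformly. As soon as $\epsilon_j\leq\epsilon$, the first summand is a nef model metric by Lemma \ref{lem:formal}(1) and (5). The second is the pull-back of a model metric with zero curvature, so it is also a nef model metric. Thus $\phi$ is nef.

Finally, let $K$ be any non-Archimedean field of characteristic zero, and let $K'$ be its completed algebraic closure. We have just constructed a nef metric $\phi$ on $L_E$ over $K'$. Put
$$\hat\phi:=\sup_{\sigma\in\Gal(\bar K/K)}\sigma^*\phi.$$
Choose a Fubini--Study metric $\chi$, defined over $K$, on an ample line bundle $B$ on $\bbp(E)$. For rational $\epsilon>0$, the bundle $L_E+\epsilon B$ is ample. By Lemma \ref{lem:nef} and (M1), $\phi+\epsilon\chi$ is a uniform limit of Fubini--Study metrics $\chi_j$ over $K'$. By density, we may assume that the sections defining $\chi_j$ are defined over $\bar K$.

The metrics $\max_\sigma\sigma^*\chi_j$ converge uniformly to $\hat\phi+\epsilon\chi$. As in \eqref{eq:newton}, we may replace the conjugates of each section by their elementary symmetric functions. This shows that $\max_\sigma\sigma^*\chi_j$ is the base change of a Fubini--Study metric over $K$. Hence $\hat\phi$ descends to a continuous metric on $L_E$ over $K$, and $\hat\phi+\epsilon\chi$ is semipositive for every rational $\epsilon>0$. This is the required nef metric.
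\end{proof}

\end{document}
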